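# Randomness beats the square-root barrier for streaming longest increasing subsequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Approximating the length of the longest increasing subsequence (LIS) of a stream of $n$ integers takes $\tilde\Theta(\sqrt n)$ space deterministically. Whether randomized algorithms can use less has been open since 2007. We show that they can. For every fixed $\varepsilon>0$, one pass and $\sqrt n/2^{(\log n)^{\Omega(1)}}$ bits suffice for a $(1-\varepsilon)$-approximation. Our algorithm never overestimates, and we prove that every algorithm with this property needs $\sqrt n/2^{(\log n)^{2/3+o(1)}}$ bits when $\varepsilon\le1/32$. The algorithm adapts the multiscale straightening idea that Mao and Rubinstein introduced for edit distance.

## 1. Introduction

A stream of at most $n$ integers from $[m]=\{1,\dots,m\}$ is read once. We want to estimate $\mathrm{LIS}$, the length of its longest strictly increasing subsequence. The parameters $n$ and $m$ are known, and the stream is fixed before the algorithm tosses its coins. Logarithms are base two.

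### Previous work

Gopalan, Jayram, Krauthgamer and Kumar [GJKK07] gave a deterministic $(1-\varepsilon)$-approximation using $O(\sqrt{n/\varepsilon})$ words. Gál and Gopalan [GG07] and Ergün and Jowhari [EJ08] proved that deterministic algorithms need $\Omega(\sqrt n)$ bits for small constant $\varepsilon$ and $m=\mathrm{poly}(n)$. Chakrabarti [Cha12] showed that these proofs cannot extend to randomized algorithms.

Gál, Kol, Saxena and Yu [GKSY26] recently extended the square-root lower bound to white-box adversaries, who see the algorithm's coins. They call the ordinary randomized case "one of the few longstanding open problems in one-pass streaming". As they record, no upper bound better than the deterministic one was known, and no lower bound better than $\Omega(\log n)$.

Randomness was known to help for large approximation factors $\alpha\ge\operatorname{polylog}n$, where $\tilde O(\sqrt n/\alpha)$ space suffices [Nim23]. The recent $o(\sqrt n)$-space algorithm of Matsumoto and Kiyomi [MK26] needs random access to the input.

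### Results

Call an algorithm *one-sided* if its output is at most the true value for every input and every outcome of its coins.

**Theorem 1.** There is an absolute constant $c>0$ with the following property. Let $n$ be sufficiently large, $m\ge2$, and $(\log n)^{-1/5}\le\varepsilon\le1/2$. There is a one-pass, polynomial-time, one-sided algorithm that outputs at least $(1-\varepsilon)\mathrm{LIS}$ with probability at least $2/3$, and always uses at most
$$\sqrt n\cdot 2^{-c\,(\varepsilon^4\log n/\log\log n)^{1/6}}\cdot\log m\quad\text{bits.}$$

For fixed $\varepsilon$ and $m=\mathrm{poly}(n)$, this is $o(\sqrt n/\log^C n)$ for every constant $C$. So the $\Omega(\sqrt n)$ lower bound is false for randomized algorithms.

The same bound holds for longest common subsequence (LCS) in the asymmetric model. There one string is streamed, and the other, of length at most $n$, is available read-only. The best previous bound was $\tilde O_\varepsilon(\sqrt n)$ [SS13, CFH+21].

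**Theorem 2.** Let $m=n$. Every one-pass one-sided algorithm that outputs at least $\frac{31}{32}\mathrm{LIS}$ with probability at least $1/2$ uses at least
$$\sqrt n\cdot 2^{-O((\log n)^{2/3}(\log\log n)^2)}\quad\text{bits.}$$

Thus, for every fixed $\varepsilon\le1/32$ and $n\le m\le\mathrm{poly}(n)$, the one-sided randomized space complexity is $\sqrt n/2^{(\log n)^{\Theta(1)}}$. The exponent of $\log n$ lies between $1/6-o(1)$ and $2/3+o(1)$. We do not determine that exponent. We also leave open whether two-sided error allows a polynomial saving.

### The idea

Mao and Rubinstein [MR26] observed that the unevenness of a bounded sequence, summed over $S$ scales, grows like $\sqrt S$ rather than $S$. (They note an analogous phenomenon in [Dru13].) An optimal alignment path can therefore be forced to be straight on a few random scales at little cost. They then subsample the straightened path to save time.

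An increasing subsequence need not be nearly straight in the (time, value) plane, because its values can jump arbitrarily. We instead straighten its path in the **(time, count)** plane, and we do not subsample.

The classical algorithm stores, for each count, the least possible last value. Suppose a subsequence gains the same count in each of $M$ consecutive intervals. Then it can be followed greedily, passing a single value from each interval to the next. For large $M$, this saves space even after we try all starting counts and slopes. Each straightened scale halves the space.

Straightening one scale changes the sequence seen by the next, so losses could compound. We control them with a monotone convex potential, a variant of the entropy argument in [MR26, Appendix B].

## 2. The algorithm

### Chains

Let $V$ be a finite totally ordered set with least element $0$ and greatest element $\infty$. Each stream item $a$ defines a nondecreasing map $g_a:V\to V$ with $g_a(\infty)=\infty$.

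A *chain* is any subsequence of the stream. Its *end from $v$* is the result of applying its maps to $v$ in order. Let $\mathrm{OPT}$ be the greatest length of a chain whose end from $0$ is finite.

- For LIS, let $g_a(v)=a$ if $v<a$, and $g_a(v)=\infty$ otherwise.
- For asymmetric LCS, let $g_a(v)$ be the first position after $v$ at which the read-only string has the symbol $a$, or $\infty$ if there is none.

We approximate $\mathrm{OPT}$, which covers both problems. A word has $O(\log(nm))$ bits.

### Parameters

Let $\gamma>0$ be a small absolute constant. Powers of two may have negative exponents. Define:

- $L=\lfloor\gamma(\varepsilon^4\log n/\log\log n)^{1/6}\rfloor$ and $G=2^L$;
- $\eta$, the largest power of two at most $\varepsilon/(2000L)$, and $H=G/\eta$;
- $M$, the least power of two at least $8L/\eta^2$;
- $T=M^S$, the least power of $M$ at least $\sqrt{nG}$, and $\kappa=T/\eta$;
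- $p$, the power of two in $[8L/S,16L/S)$.

The assumption on $\varepsilon$ gives $L/\log\log n\to\infty$. Also $M=O(L^3/\varepsilon^2)$. For large $n$ we therefore have
$$M\le\log n,\quad S\ge\frac{\log n}{2\log\log n},\quad 1+\log H\le2L,\quad \eta\sqrt T\ge MG,\quad p\le1.\tag{1}$$

Cut the stream into $T$ consecutive *blocks* of at most $\lceil n/T\rceil$ items, the last ones possibly empty. The blocks are the leaves, at level $0$, of a complete $M$-ary tree of height $S$. We identify a node $J$ with its interval of blocks. We write $|J|$ for the number of those blocks and $J_1,\dots,J_M$ for its children.

Make each level $s$ with $S/2<s\le S$ *active* independently with probability $p$. This is the only randomness used. Let $s_1<\dots<s_A$ be the active levels, and put $s_0=0$. If $A<L$, output $0$ and stop.

Otherwise, run the following in parallel for each guess $k\in\{1,2,4,\dots,2^{\lceil\log n\rceil}\}$. Under guess $k$, every item has *weight* $\kappa/k$.

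### Tables

The algorithm stores the current block $t$. Let $\Phi_t(c,v)$ be the least end from $v$ of a chain in block $t$ with weight at least $c$, or $\infty$ if there is none. This function is nondecreasing in both arguments.

To evaluate it, scan the stored block while keeping the least end for each chain length. This takes $O(\lceil n/T\rceil)$ words of scratch space, which all evaluations share.

A *table* with unit $u$ and cap $W$ is an array $P$ of elements of $V$, indexed by the multiples of $u$ in $[0,W]$. The *initial table from $v$* has $P[0]=v$ and all other entries $\infty$. The *block update* for block $t$ replaces $P$ by
$$P'[d]=\min_{\text{indices }c\le d}\Phi_t(d-c,P[c]).$$
Block updates on a rounded table are essentially the algorithm of [GJKK07].

### The recursive procedure

The procedure $\mathrm{Scan}_j(I,v,W)$ takes a node $I$ of level at least $s_j$, a value $v$, and a power of two $W\ge|I|$. It runs while the blocks of $I$ arrive and returns a table with cap $W$.

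**Case $j=0$.** Start with the initial table from $v$, with unit $1$. Apply the block update for each block of $I$.

**Case $j\ge1$.** Start with the initial table $P$ from $v$, with unit $G$. Process the level-$s_j$ nodes $J\subseteq I$ in order. While $J$ arrives, run the following in parallel.

1. *Coarse copy.* Set $Q=P$, and apply to $Q$ the block update for each block of $J$.

2. *Straight trials.* Run one trial for each triple $(Z,z,c)$ such that
   - $Z$ is a power of two with $|J|\le Z\le\min(W,H|J|)$;
   - $z$ is a multiple of $\eta Z$ in $[Z,2Z)$;
   - $c$ is a multiple of $\eta Z$ in $[0,W)$.

   The trial starts with $v'=P[c]$. For $i=1,\dots,M$ in turn, it sets
   $$v'\leftarrow\mathrm{Scan}_{j-1}(J_i,v',2Z/M)\,[z/M].$$

When $J$ ends, set each $P[d]$ to the minimum of $Q[d]$ and the final values of all trials with $c+z\ge d$. After the last $J$, return $P$.

These calls are well defined. Since $|J|\ge\sqrt T$, (1) shows that $\eta Z/M$ is a multiple of $G$, so $c$ and $z/M$ are valid indices. Also, $J_i$ has level $s_j-1\ge s_{j-1}$, and $2Z/M\ge|J_i|$.

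**Output.** For each guess $k$, run $\mathrm{Scan}_A(\mathrm{root},0,\kappa)$, and let $d_k$ be the largest index with a finite entry. Output $\max_k d_kk/\kappa$.

## 3. Proof of Theorem 1

### One-sidedness and space

Every finite entry $P[d]$ in a call from $v$ is the end from $v$ of a chain of weight at least $d$, lying in the blocks that the call has read. This holds initially. By induction on $j$, block updates and trials preserve it, because they concatenate chains from consecutive intervals. Hence the output never exceeds $\mathrm{OPT}$.

**Lemma 3.** Apart from the stored block and the scratch space, $\mathrm{Scan}_j(I,v,W)$ uses $O((2^{-j}+1/G)W)$ words.

*Proof.* We prove a bound of the form $R_jW$. Clearly we can take $R_0=O(1)$.

Let $j\ge1$. By (1) there are at most $2L$ choices of $Z$, and each has $W/(\eta^2Z)$ trials. The total number of trials is at most $2LW/(\eta^2\sqrt T)\le W/G$. So the tables and the bookkeeping for the trials take $O(W/G)$ words.

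Each trial runs one recursive call at a time, with cap $2Z/M$. Therefore
$$R_j\le O(1/G)+2L\cdot\frac{2}{\eta^2M}R_{j-1}\le O(1/G)+\tfrac12R_{j-1}.$$
The lemma follows. ∎

Since $A\ge L$, the whole algorithm uses
$$O\!\left(\frac{\kappa}{G}\log n+\Big\lceil\frac nT\Big\rceil\right)=O\!\left(\frac{M\log n}{\eta}\sqrt{\frac nG}\right)$$
words. For large $n$ this is at most $\sqrt n\,2^{-L/3}\log m$ bits, as required. The work per block is polynomial in the number of stored words and the input size.

### What the algorithm is guaranteed to find

Assume $\mathrm{OPT}\ge1$. Fix an optimal chain and the guess $k$ with $k/2<\mathrm{OPT}\le k$. The chain has weight $w^*\in(\kappa/2,\kappa]$.

Let $x_t$ be its weight in block $t$, rounded down to an integer. Let $v_t$ be the end from $0$ of its part in blocks $1,\dots,t$, with $v_0=0$. Then
$$\Phi_t(x_t,v_{t-1})\le v_t<\infty,\qquad w^*-\eta\kappa\le\sum_tx_t\le\kappa.\tag{2}$$

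For the analysis, we assign a *credit* $y(J)$ to each node. A leaf $t$ has credit $x_t$. For an internal node, put
$$Y(J)=\sum_iy(J_i),\qquad \mu(J)=M\min_iy(J_i).$$
Call $J$ *heavy* if $Y(J)>H|J|$. On an inactive level, set $y(J)=Y(J)$. On an active level, set
$$y(J)=\begin{cases}(1-\eta)Y(J)&\text{if $J$ is heavy},\\ (1-2\eta)\mu(J)&\text{if $J$ is not heavy and }\mu(J)\ge|J|,\\ 0&\text{otherwise.}\end{cases}$$
In all cases $0\le y(J)\le Y(J)\le\sum_{t\in J}x_t$.

**Lemma 4.** Let $I$ consist of blocks $a+1,\dots,b$, and let $v\le v_a$. The table returned by $\mathrm{Scan}_j(I,v,W)$ satisfies $P[d]\le v_b$ for every index $d\le\sum_Jy(J)$, where the sum is over the level-$s_j$ nodes in $I$.

*Proof.* Say that a table *reaches $c$ at time $t$* if $P[d]\le v_t$ for every index $d\le c$. We allow $c>W$, so a table that reaches $W$ reaches every number. The initial table reaches $0$ at time $a$.

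Suppose a table with unit $u$ reaches a multiple $c$ of $u$ at time $t-1$. We claim that after the block update it reaches $c+u\lfloor x_t/u\rfloor$ at time $t$. For an index $d$ up to this number, put $c'=\min(c,d)$. Then
$$P'[d]\le\Phi_t(d-c',P[c'])\le\Phi_t(x_t,v_{t-1})\le v_t.$$
This proves the claim, and hence the lemma for $j=0$.

Let $j\ge1$. Suppose $P$ reaches a multiple $c$ of $G$ when $J$ begins. It suffices to show that, when $J$ ends, it reaches a multiple of $G$ that is at least $c+y(J)$.

By the claim, the coarse copy reaches $c+\sum_{t\in J}G\lfloor x_t/G\rfloor$. This suffices if $c\ge W$ or $y(J)=0$. It also suffices if $J$ is heavy, because then the gain is at least $Y(J)-G|J|\ge(1-\eta)Y(J)$.

In the remaining case, $c<W$ and $|J|\le\mu(J)\le H|J|$. The levels strictly between $s_{j-1}$ and $s_j$ are inactive, so $y(J_i)$ is the total credit of the level-$s_{j-1}$ nodes in $J_i$. Consider any trial $(Z,z,c_0)$ with $c_0\le c$ and $z\le\mu(J)$. It has $z/M\le y(J_i)$ for every $i$. Applying the induction hypothesis to its $M$ calls in order shows that the new table reaches $c_0+z$.

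Let $Z$ be the largest power of two at most $\mu(J)$. If $Z>W$, the trial $(W,W,0)$ exists and makes the table reach $W$. Otherwise, round $\mu(J)$ and $c$ down to multiples $z$ and $c_0$ of $\eta Z$. Then the trial $(Z,z,c_0)$ exists, $c_0+z$ is a multiple of $G$, and
$$c_0+z\ge c+\mu(J)-2\eta Z\ge c+y(J).\qquad∎$$

In particular,
$$d_k\ge y(\mathrm{root})-G.\tag{3}$$

### Random straightening loses little

For $1\le s\le S$, define the deviation at level $s$ by
$$D_s=\sum_{J\text{ at level }s,\ J\text{ not heavy}}\bigl(Y(J)-\mu(J)\bigr).$$
It depends only on the coins of levels below $s$.

**Lemma 5.** For every outcome of the coins, $\sum_sD_s\le\kappa\sqrt{8LMS}$.

*Proof.* Define $\varphi$ on $[0,\infty)$ by $\varphi(0)=0$ and $\varphi'(x)=\ln(1+\min(x,H))$. It is convex and nondecreasing, and $0\le\varphi(x)\le2Lx$ by (1). Put
$$\Psi_s=\sum_{J\text{ at level }s}|J|\,\varphi\bigl(y(J)/|J|\bigr).$$
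Then $\Psi_0\le2L\kappa$ and $\Psi_S\ge0$.

Fix a node $J$ at level $s$. Its children have densities $\rho_i=y(J_i)/|J_i|$, with mean $\rho=Y(J)/|J|$ and minimum $\mu(J)/|J|$. Since $y(J)\le Y(J)$ and $\varphi$ is nondecreasing, $J$ contributes to $\Psi_{s-1}-\Psi_s$ at least
$$\frac{|J|}{M}\sum_i\Bigl(\varphi(\rho_i)-\varphi(\rho)-\varphi'(\rho)(\rho_i-\rho)\Bigr).$$
Every term is nonnegative by convexity.

If $J$ is not heavy, then $\varphi''\ge1/(1+\rho)$ on $(0,\rho)$. The child of least density alone then contributes at least
$$\frac{|J|}{M}\cdot\frac{(\rho-\min_i\rho_i)^2}{2(1+\rho)}=\frac{(Y(J)-\mu(J))^2}{2M(|J|+Y(J))}.$$
The denominators on one level sum to at most $2M(T+\kappa)\le4M\kappa$. By Cauchy–Schwarz,
$$D_s^2\le4M\kappa\,(\Psi_{s-1}-\Psi_s).$$
Summing over $s$ gives $\sum_sD_s^2\le8LM\kappa^2$. A second application of Cauchy–Schwarz proves the lemma. ∎

An inactive level preserves the total credit. An active level $s$ reduces it by at most $D_s+2\eta\kappa+T=D_s+3\eta\kappa$. The coin of level $s$ is independent of $D_s$. So the total loss $\Delta=\sum_tx_t-y(\mathrm{root})\ge0$ satisfies
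$$\mathbb E\Delta\le p\,\mathbb E\sum_s(D_s+3\eta\kappa)\le16L\kappa\sqrt{8LM/S}+48L\eta\kappa.$$

The second term is at most $\varepsilon\kappa/40$. The first is $O(\kappa L^3/(\varepsilon\sqrt S))=O(\gamma^3\varepsilon\kappa)$, which is also at most $\varepsilon\kappa/40$ for small $\gamma$. By Markov's inequality, $\Delta\le\varepsilon\kappa/4$ with probability at least $4/5$.

The number $A$ of active levels is binomial with mean at least $4L$. By Chebyshev's inequality, $\Pr[A<L]\le4/(9L)\le1/9$.

With probability at least $1-\frac15-\frac19>\frac23$, both $A\ge L$ and $\Delta\le\varepsilon\kappa/4$ hold. In that case (2), (3) and $G\le\eta\kappa$ give
$$d_k\ge w^*-2\eta\kappa-\varepsilon\kappa/4\ge w^*-\varepsilon\kappa/2\ge(1-\varepsilon)w^*.$$
The output is then at least $(1-\varepsilon)\mathrm{OPT}$. This proves Theorem 1 and its LCS version. ∎

## 4. Proof of Theorem 2

A long increasing subsequence can be verified with $O(\log n)$ bits once its location is known. The lower bound must therefore hide that location.

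We build a stream in which about $\sqrt n$ candidates are alive at a typical time. Only a few of them matter, and which ones is revealed later. A small-space algorithm can protect few candidates from a cut-and-paste forgery. Being one-sided, it must give an answer that is valid for the forged stream too.

Notation in this section is independent of Sections 2 and 3. Let $q=\lceil(\log n)^{1/3}\rceil$, and take $n$ large enough that $q\ge24$.

### Skeletons

A *skeleton of size $w\ge q$* is a random set of *cells*. Each cell has a time *slot* and a *height* in $[w^2]$. Distinct cells have distinct heights but may share a slot.

If $w<2q^3$, the skeleton has $w$ cells, and the $i$-th has slot $i$ and height $i$. Otherwise put
$$r=\lfloor(1-1/q)w/2\rfloor,\qquad u=\lfloor w/(2q^2)\rfloor,\qquad a=w-2r-u.$$
We have $w/q\le a+u\le w/q+2$ and $2r/q\le w/q-w/q^2$. It follows that
$$q\le u\le a\le\frac{2w}q\le r,\qquad w\le4q^2u,\qquad a-u\ge\frac{2r}q,\qquad a+u+\frac{2r}q\le\frac{2w}q.\tag{4}$$

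Draw five independent skeletons $E,C_1,C_2,F,F'$ of sizes $a,r,r,a,u$. In this order, they occupy five consecutive ranges of slots, called *phases*. Each $C_i$ appears as two identical copies $C_i^0$ and $C_i^1$, which occupy the same slots. This gives seven *parts*.

Draw an independent uniform bit $\sigma$, the *selector*. Reserve nine disjoint height ranges, in the following order from bottom to top:
$$[F]_1,\quad C_1^0,\quad C_2^0,\quad [F]_0,\quad [F']_0,\quad E,\quad C_1^1,\quad C_2^1,\quad [F']_1.$$
Translate each part into its range, placing $F$ and $F'$ in the ranges with subscript $\sigma$. The ranges fit, because $4r^2+3a^2+2u^2\le w^2$.

Call $C_1^b\cup C_2^b$ *row $b$*. Row $1-\sigma$ is *wrong* and has *penalty* $u$. Wrong rows inside the parts remain wrong and keep their penalties. Rows in different copies count as different rows.

By induction, there are $w$ cells with strictly increasing slots and heights. For $\sigma=0$, use row $0$, then $F$, then $F'$. For $\sigma=1$, use $E$, then row $1$, then $F'$.

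Write $x\prec y$ if $\mathrm{slot}(x)\le\mathrm{slot}(y)$ and $\mathrm{height}(x)<\mathrm{height}(y)$. Let $\pi(x)$ be the total penalty of the wrong rows containing $x$. Let $\pi(x,y)$ be the total penalty of those containing $x$ but not $y$.

Finally, define a *rank* $\rho$. In the base case the $i$-th cell has rank $i$. Otherwise, the rank of a cell is its rank in its part plus the following offset.

| Part | $E$ | $C_1^0$ | $C_2^0$ | $C_1^1$ | $C_2^1$ | $F$ | $F'$ |
|---|---|---|---|---|---|---|---|
| Offset | $0$ | $0$ | $r$ | $a$ | $a+r$ | $2r$ | $2r+a$ |
| Top (offset plus size) | $a$ | $r$ | $2r$ | $a+r$ | $a+2r$ | $2r+a$ | $w$ |

**Lemma 6.** In every skeleton of size $w$:

1. $\rho(x)\ge1$ and $\rho(x)+\pi(x)\le w$.
2. If $\mathrm{slot}(x)\le\mathrm{slot}(y)$, then $\rho(x)+\pi(x)+1-\rho(y)\le2w/q$.
3. If $x\prec y$, then $\rho(y)\ge\rho(x)+1+\pi(x,y)$.

*Proof.* The base case is immediate, since $w\ge q$. For the induction step, let $\rho'$ and $\pi'$ denote rank and penalty within a part.

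*Statement 1.* By induction, $\rho(x)+\pi'(x)$ is at most the top of the part containing $x$. Every top is at most $w$, and the tops in the two rows are at most $w-u$.

*Statement 2.* Suppose $x$ and $y$ are in the same phase. For $E$, $F$ and $F'$, apply induction. For $C_i$, the two copies are identical, so induction bounds the expression by $a+u+2r/q\le2w/q$.

Now suppose $y$ is in a later phase. The top of $x$'s part exceeds the offset of $y$'s part by at most $a$. So the expression is at most $a+u\le2w/q$.

*Statement 3.* If $x$ and $y$ are in the same part, apply induction. If they are in different parts of one phase, then $x\in C_i^0$ and $y\in C_i^1$. Statement 2 for $C_i$, together with (4), gives
$$\rho(y)-\rho(x)=a+\rho'(y)-\rho'(x)\ge a+1+\pi'(x)-2r/q\ge1+\pi'(x)+u.$$

Suppose $y$ is in a later phase. By statement 1 within $x$'s part, it suffices to check two things. The offset of $y$'s part must be at least the top of $x$'s part. It must also be larger by at least $u$ if the move leaves the wrong row. The height order permits only the following moves.

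- From $E$ to row $1$ or $F'$, from $F$ to $F'$, or from $C_1^b$ to $C_2^b$. The offset is at least the top, and no row is left.
- From $C_1^0$ to $C_2^1$, or from row $0$ to $F'$. The offset exceeds the top by at least $a\ge u$.
- From row $0$ to $F$ when $\sigma=0$, or from row $1$ to $F'$ when $\sigma=1$. The offset is at least the top, and the row being left is not wrong. ∎

Call a cell *relevant* if it lies in at most $q^2$ wrong rows.

**Lemma 7.** Let $X$ be a set of cells totally ordered by $\prec$. Then $|X|\le w$, and at most $4(w-|X|)$ cells of $X$ are not relevant.

*Proof.* Sum statement 3 of Lemma 6 over consecutive cells of $X$, and apply statement 1 to the first and last cells. Each wrong row meeting $X$ is counted at its last cell in $X$. Hence
$$|X|+\sum_{\text{wrong rows }R\text{ meeting }X}\mathrm{penalty}(R)\le w.$$
In particular $|X|\le w$. Apply this last bound inside the sub-skeleton in which a wrong row $R$ was created. With (4), it gives $|X\cap R|\le4q^2\,\mathrm{penalty}(R)$.

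Therefore $\sum_R|X\cap R|\le4q^2(w-|X|)$, where the sum is over wrong rows. Each cell of $X$ that is not relevant contributes more than $q^2$ to this sum. ∎

A slot is specified by a nested sequence of phases. Let its *depth* $d$ be the number of these phases of type $C_1$ or $C_2$. Then $d\le\log w$, and the slot contains $2^d$ cells, labelled by their row choices in $\{0,1\}^d$.

A cell is relevant exactly when its label is within Hamming distance $q^2$ of the corresponding $d$ selectors. These selectors are independent and uniform, and **they affect only the heights of cells in later slots**.

Each label is therefore relevant with probability at most $\beta2^{-d}$, where $\beta=(1+\log w)^{q^2}$. The next lemma shows that few slots have small depth.

**Lemma 8.** Put $\theta=1/\log q$ and $\alpha=1-\theta+24/q$. Then $N(w):=\sum_{\text{slots}}2^{-\theta d}\le2q^3w^\alpha$.

*Proof.* In the base case, $N(w)=w<2q^3$. Otherwise,
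$$N(w)=2^{1-\theta}N(r)+2N(a)+N(u).$$
We have $r\le w/2$ and $a,u\le2w/q$. Also $(2/q)^\alpha\le(2/q)^{1-\theta}\le4/q$. By induction,
$$\frac{N(w)}{2q^3w^\alpha}\le2^{-24/q}+\frac{12}q\le1,$$
where the last step uses $2^{-x}\le1-x/2$ on $[0,1]$. ∎

### Honest and forged streams

Let $\ell=\lceil32\ln n\rceil$ and $w=\lfloor\sqrt{n/(4\ell)}\rfloor$. Draw a skeleton of size $w$.

The stream presents the slots in order. Each slot has rounds $i=0,\dots,\ell-1$, and each round has two halves. Each half lists one item for every cell of the slot, in a fixed order of labels. In round $i$, a cell of height $h$ has two bits $\xi,\xi'$, and its items in the two halves are
$$4\ell(h-1)+4i+1+2\xi\qquad\text{and}\qquad4\ell(h-1)+4i+2+2\xi'.$$
This pair is increasing unless $(\xi,\xi')=(1,0)$, in which case we call it *broken*.

The stream has at most $2\ell w^2\le n$ items, all in $[n]$. If its length must be exactly $n$, append copies of $1$.

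In the *honest* stream, each pair has $\xi=\xi'$, chosen uniformly and independently. Every cell is then an increasing sequence of length $2\ell$, so $\mathrm{LIS}\ge2\ell w$.

Consider an algorithm as in Theorem 2, with at most $2^s$ states at each position. Its transitions may depend on the position and on its entire random string. By averaging, fix that string so that the algorithm outputs at least $\frac{31}{32}\cdot2\ell w$ with probability at least $1/2$ over honest streams. The resulting deterministic algorithm never overestimates.

Construct the *forged* stream as follows. For each round, look at the states of the honest run just before and just after the first half. Replace the bit vector of that half by a uniformly random vector that causes the same transition. Use fresh randomness in each round, and leave the second halves unchanged. The algorithm gives the same output on both streams.

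Call a cell *intact* if fewer than $\ell/8$ of its pairs are broken in the forged stream.

**Lemma 9.** In each slot, the expected number of intact cells is at most $s\ell+2$.

*Proof.* Condition on the skeleton and on everything before the slot. Let $K\le n$ be the number of cells in the slot.

Given the previous rounds, the honest vector of a round has entropy $K$. The state after the first half partitions the possible vectors into at most $2^s$ classes. The forged vector is uniform in the class of the honest vector. Its entropy given the honest vector thus equals the entropy of the honest vector given its class, which is at least $K-s$.

By the chain rule, the $2K\ell$ bits of the forged slot have entropy at least $2K\ell-s\ell$. So their distribution has relative entropy at most $s\ell$ with respect to the uniform distribution $U$.

Under $U$, the cells are independent, and each pair is broken independently with probability $1/4$. By Hoeffding's inequality, a cell is intact with probability at most $\exp(-\ell/32)\le1/n$.

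Let $f$ be the number of intact cells. The standard entropy inequality $\mathbb E_\nu f\le D(\nu\|U)+\log\mathbb E_U2^f$, a consequence of Jensen's inequality, gives
$$\mathbb Ef\le s\ell+K\log(1+1/n)\le s\ell+2.\qquad∎$$

### Completing the proof

Let $B$ be the number of cells that are both intact and relevant. We bound $\mathbb EB$ from above and from below.

Consider a slot of depth $d$. Its $d$ selectors affect only later slots, so the set of intact labels is independent of them. By Lemma 9, the slot contributes to $\mathbb EB$ at most
$$\beta\min\{1,(s\ell+2)2^{-d}\}\le\beta(s\ell+2)^\theta2^{-\theta d}.$$
Lemma 8 now gives
$$\mathbb EB\le2q^3\beta\,(s\ell+2)^\theta\,w^{1-\theta+24/q}.\tag{5}$$

For the lower bound, take any increasing subsequence of the forged stream. The set $X$ of cells that it visits is totally ordered by $\prec$. An intact cell contributes at most $2\ell$ items, and any other cell at most $\frac{15}{16}\cdot2\ell$. By Lemma 7, at most $B+4(w-|X|)$ cells of $X$ are intact, and $|X|\le w$. So the length of the subsequence is at most
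$$2\ell\left(\frac{15}{16}|X|+\frac{B+4(w-|X|)}{16}\right)\le2\ell\cdot\frac{15w+B}{16}.$$

With probability at least $1/2$, the algorithm outputs at least $\frac{31}{32}\cdot2\ell w$ on the forged stream. It never overestimates, so in that event $B\ge w/2$. Hence $\mathbb EB\ge w/4$.

Comparing this with (5) and using $1/\theta=\log q$, we get
$$s\ell+2\ \ge\ w\cdot\bigl(8q^3\beta\,w^{24/q}\bigr)^{-\log q}.$$
Here $\log\beta=O((\log n)^{2/3}\log\log n)$, $(\log w)/q=O((\log n)^{2/3})$, and $\log q=O(\log\log n)$. Since $w=\Theta(\sqrt{n/\log n})$ and $\ell=O(\log n)$, Theorem 2 follows. ∎

## References

- [CFH+21] K. Cheng, A. Farhadi, M. Hajiaghayi, Z. Jin, X. Li, A. Rubinstein, S. Seddighin, Y. Zheng. Streaming and small space approximation algorithms for edit distance and longest common subsequence. ICALP 2021.
- [Cha12] A. Chakrabarti. A note on randomized streaming space bounds for the longest increasing subsequence problem. Information Processing Letters, 2012; ECCC TR10-100.
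- [Dru13] A. Drucker. High-confidence predictions under adversarial uncertainty. ACM Transactions on Computation Theory, 2013.
- [EJ08] F. Ergün, H. Jowhari. On distance to monotonicity and longest increasing subsequence of a data stream. SODA 2008.
- [GG07] A. Gál, P. Gopalan. Lower bounds on streaming algorithms for approximating the length of the longest increasing subsequence. FOCS 2007.
- [GJKK07] P. Gopalan, T. S. Jayram, R. Krauthgamer, R. Kumar. Estimating the sortedness of a data stream. SODA 2007.
- [GKSY26] A. Gál, G. Kol, R. R. Saxena, H. Yu. Optimal white-box adversarial streaming lower bounds for approximating LIS length. ITCS 2026; ECCC TR25-197.
- [MK26] N. Matsumoto, M. Kiyomi. Breaking the square-root space barrier for longest increasing subsequence. arXiv:2611.31831.
- [MR26] X. Mao, A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702.
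- [Nim23] R. Nimavat. Graph theory and its uses in graph algorithms and beyond. arXiv:2308.15473, Chapter 4.
- [SS13] M. Saks, C. Seshadhri. Space efficient streaming algorithms for the distance to monotonicity and asymmetric edit distance. SODA 2013.
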